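\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\tr}{{\mathsf T}}
\newcommand{\hg}{\widehat{\gamma}}

\begin{document}
\parskip 5pt

\begin{center}
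{\Large\bf Sharp lower bounds for the bi-$\gamma$-coefficients\\[3pt] of flag manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
The $1/k$-Eulerian polynomials, whose bi-$\gamma$-coefficients were interpreted by Yan, Yang and Lin, are $h$-polynomials of flag balls with induced boundary. We study the same coefficients for an arbitrary flag triangulation of a compact connected manifold whose boundary is empty or induced. We bound them from below by explicit combinations of mod $2$ Betti numbers, with sharp constants. This is a flag analogue of the generalized lower bound theorem for manifolds. It extends to all manifolds the inequalities conjectured for spheres and balls by Charney--Davis, Gal and Athanasiadis. It also proves, for mod $2$ and rational homology, the conjecture of Bibby, Odesky, Wang, Wang, Zhang and Zheng that flag $3$-manifolds satisfy $\gamma_2\geq16\beta_1$. The proof has three steps:
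\begin{itemize}
\item produce commuting linear forms with generic matrix coefficients, some of which square to zero in the face ring;
\item use them to build a complex whose Euler characteristic is governed by a given coefficient, and control the cohomology of its square;
\item pass from the square back to the complex by taking diagonals of matrices in characteristic two.
\end{itemize}

\section{Introduction}

The {\em $1/k$-Eulerian polynomials} $A_n^{(k)}(x)$ of Savage and Viswanathan \cite{SV} are determined by $A_1^{(k)}(x)=1$ and
\begin{equation}\label{rec}
A_{n+1}^{(k)}(x)=(1+knx)A_n^{(k)}(x)+kx(1-x)\frac{d}{dx}A_n^{(k)}(x).
\end{equation}
The case $k=1$ gives the Eulerian polynomials. These are {\em $\gamma$-positive}, that is, nonnegative combinations of the polynomials $x^i(1+x)^{n-1-2i}$. For $k>1$ symmetry is lost. However, a polynomial of degree $m$ has a unique expression $a(x)+xb(x)$ with $a$ and $b$ symmetric about $m/2$ and $(m-1)/2$; see \cite{BS}. It is {\em bi-$\gamma$-positive} if $a$ and $b$ are $\gamma$-positive. Ma, Ma, Yeh and Yeh \cite{MMYY} showed that $A_n^{(k)}(x)$ has this property. Yan, Yang and Lin \cite{YYL}, pursuing a program of Athanasiadis \cite{A18}, found forests that are counted by the two families of coefficients.

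The geometric side of that program concerns {\em flag} simplicial complexes, whose faces are the cliques of a graph. Gal \cite{Gal} conjectured that the $h$-polynomial of a flag homology sphere is $\gamma$-positive, which strengthens the Charney--Davis conjecture \cite{CD}. Davis and Okun \cite{DO} settled dimension three, and Karu \cite{Karu} settled order complexes; see \cite{NZ} for recent related bounds. For a ball $\Delta$ with an interior vertex, the two symmetric parts of $h(\Delta,x)$ are $h(\partial\Delta,x)$ and the {\em theta polynomial} $h(\Delta,x)-h(\partial\Delta,x)$. Athanasiadis \cite{A22} conjectured that the latter is $\gamma$-positive when $\Delta$ is flag and $\partial\Delta$ is induced. He showed that this is equivalent to the Link Conjecture of Chudnovsky and Nevo \cite{CN}. The polynomials $A_n^{(k)}(x)$ belong to this setting (Example~\ref{exEuler}).

For general manifolds, plain positivity is the wrong statement. Topology can force the coefficients to be large, and it can also make them negative. Without the flag hypothesis this effect is well understood. A closed connected triangulated $(d-1)$-manifold with Betti numbers $\beta_j$ satisfies
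\begin{equation}\label{classical}
h_i-h_{i-1}\geq\binom{d+1}{i}\sum_{j=1}^{i-1}(-1)^{i-1-j}\beta_j\qquad(1\leq i\leq d/2).
\end{equation}
This follows from work of Novik--Swartz \cite{NS} and Murai--Nevo \cite{MNe}, together with the Lefschetz theorem for spheres \cite{APP,PaP}. Murai and Novik \cite{MNo} treated manifolds with boundary. For flag manifolds, Bibby, Odesky, Wang, Wang, Zhang and Zheng \cite{BOW} were led by computer experiments to conjecture the inequality $\gamma_2\geq16\beta_1$ in dimension three.

The aim of this paper is to find and prove the flag counterpart of \eqref{classical} in every dimension, for both families of bi-$\gamma$-coefficients.

\section{Main result}

We first fix terminology. Homology has coefficients in $\FF_2$, and $\beta_j$ is the $j$-th Betti number. A pure $(d-1)$-dimensional simplicial complex $\Delta$ is a {\em homology manifold} if the link of every nonempty face is a homology sphere or a homology ball. Its {\em boundary} $\partial\Delta$ consists of $\emptyset$ and the faces of the second kind. It is either a closed homology $(d-2)$-manifold or $\{\emptyset\}$, and in the latter case $\Delta$ is {\em closed}. The boundary is {\em induced} if it contains every face whose vertices all lie in it. Every triangulation of a compact manifold is a homology manifold.

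Write $f_j$ for the number of $j$-dimensional faces, and $h(\Delta,x)=\sum_{\sigma\in\Delta}x^{|\sigma|}(1-x)^{d-|\sigma|}$. Any polynomial $p(x)$ has a unique power series expansion $\sum_{i\geq0}c_ix^i(1+x)^{d-2i}$. Since $[x^m](1-x)(1+x)^{2m-1}=0$ for $m\geq1$, we have
\begin{equation}\label{coef}
c_i=[x^i]\,\frac{(1-x)\,p(x)}{(1+x)^{d-2i+1}}.
\end{equation}

\begin{definition}[Bi-$\gamma$-coefficients]
For closed $\Delta$, let $\gamma_i(\Delta)$ be the coefficient $c_i$ of $h(\Delta,x)$. If $\Delta$ is not closed, define $\hg_i(\Delta)$ by
$$
h(\Delta,x)=\sum_{i\geq0}\gamma_i(\partial\Delta)\,x^i(1+x)^{d-1-2i}+\sum_{i\geq1}\hg_i(\Delta)\,x^i(1+x)^{d-2i}.
$$
\end{definition}

The constants in our bounds are
$$
N(d,i)=4^i\binom{d/2}{i}\qquad\text{and}\qquad N^{\pm}(d,i)=\frac{N(d,i)\pm N(d-1,i)}{2}.
$$

\begin{theorem}\label{main}
Let $\Delta$ be a connected flag homology manifold of dimension $d-1$, and let $1\leq i\leq d/2$. If $\Delta$ is closed, then
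\begin{equation}\label{closed}
\gamma_i(\Delta)\geq N(d,i)\sum_{j=1}^{i-1}(-1)^{i-1-j}\beta_j(\Delta).
\end{equation}
If $\Delta$ is not closed and $\partial\Delta$ is induced, then
\begin{equation}\label{bdry}
\hg_i(\Delta)\geq\sum_{j=1}^{i-1}(-1)^{i-1-j}\Big(N^+(d,i)\,\beta_j(\Delta,\partial\Delta)+N^-(d,i)\,\beta_j(\Delta)\Big).
\end{equation}
\end{theorem}

By the universal coefficient theorem, the alternating sums do not increase when $\FF_2$ is replaced by $\mathbb Q$. So the bounds also hold for rational Betti numbers. The cases $i=2$ and $i=d/2$ of \eqref{closed} read as follows; for the second, recall that $h(\Delta,x)$ is symmetric when $d$ is even.

\begin{corollary}\label{cor}
Let $\Delta$ be a closed connected flag homology $(d-1)$-manifold.
\begin{itemize}
\item[(a)] If $d\geq4$, then $f_1\geq(2d-3)f_0+2d(d-2)(\beta_1-1)$.
\item[(b)] If $d=2m$, then
$(-1)^m\sum_{\sigma\in\Delta}(-1/2)^{|\sigma|}\geq\sum_{j=1}^{m-1}(-1)^{m-1-j}\beta_j$.
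\end{itemize}
\end{corollary}

For $d=4$, both parts become the inequality $f_1-5f_0+16\geq16\beta_1$ of \cite{BOW}. For spheres and balls over $\FF_2$ the Betti terms vanish, and Theorem~\ref{main} reduces to the inequalities of \cite{Gal,A22}. Our proof does not assume these special cases. It does not cover Betti numbers in odd characteristic, which the conjecture of \cite{BOW} also allows.

\begin{example}[The $1/k$-Eulerian polynomials]\label{exEuler}
We build balls $\Gamma_n$ with partially ordered vertices, starting from a point $\Gamma_1$. Triangulate $\Gamma_n\times[0,k]$ by the chains in the product order that project to a face of $\Gamma_n$ and into some $\{j,j+1\}$. Then cone off $\Gamma_n\times\{k\}$ with a new vertex, placed below $\Gamma_n\times\{k\}$ in the order. The result $\Gamma_{n+1}$ is a flag ball. By induction its boundary vertices form a lower set, and its boundary is induced. The Hilbert functions $H_n$ of the face rings satisfy
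$$
H_{n+1}(m)=(km+1)H_n(m)+\sum_{m'<m}H_n(m').
$$
This is \eqref{rec}, so $h(\Gamma_n,x)=A_n^{(k)}(x)$. Hence $\gamma_i(\partial\Gamma_n)$ and $\hg_i(\Gamma_n)$ are the forest numbers of \cite{YYL}.
\end{example}

\begin{example}[Sharpness]\label{exSharp}
Let $O_a$ be the ordinal sum of $a+1$ antichains of size two. The order complex $\Delta_{a,b}$ of $O_a\times O_b$ is a flag triangulation of $S^a\times S^b$, with $d=a+b+1$. Put $q=(1-x)/(1+x)$ and $z=x/(1+x)^2$, so that $q^2=1-4z$. For $m\geq1$, the number of $m$-element multichains in $O_a$ is $[x^m]q^{-a-1}$. It is a polynomial $Z_a(m)$ of degree $a$, with $Z_a(-m)=(-1)^aZ_a(m)$ and $Z_a(0)=1+(-1)^a$. As $x\frac{d}{dx}q^{-m}=\frac m2(1-q^2)q^{-m-1}$, we get
$$
\sum_i\gamma_i(\Delta_{a,b})z^i=q^d\Big(1-Z_a(0)+Z_a\big(x\tfrac{d}{dx}\big)q^{-b-1}\Big)=p(z)-(-1)^a(1-4z)^{d/2}
$$
with $\deg p\leq a$. Thus $\gamma_i(\Delta_{a,b})=(-1)^{i-1-a}N(d,i)$ for all $i>a$.

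Deleting a maximal element of $O_a$ or of $O_b$ gives flag triangulations of $D^a\times S^b$ and $S^a\times D^b$. Their boundaries $\Delta_{a-1,b}$ and $\Delta_{a,b-1}$ are induced, and both have double $\Delta_{a,b}$. In general $2\hg_i(\Delta)$ equals $\gamma_i$ of the double minus $\gamma_i(\partial\Delta)$. So for $i>a$ these two complexes have $\hg_i=(-1)^{i-1-a}N^{+}(d,i)$ and $\hg_i=(-1)^{i-1-a}N^{-}(d,i)$. Taking $1\leq a<i\leq d/2$, we see that each single term of \eqref{closed} and \eqref{bdry} is attained with equality.
\end{example}

The remaining sections prove Theorem~\ref{main}. Section~\ref{S3} constructs the linear forms. Section~\ref{S4} introduces a cochain complex and studies its square. Section~\ref{S5} deduces a vanishing theorem for the complex and reads off the inequalities. The idea of squaring generic elements in characteristic two comes from the anisotropy method of Papadakis and Petrotou \cite{PaP,APP}. The vanishing theorem plays the role that $\ell^2$-homology has in \cite{DO}. Betti numbers enter through local cohomology and the partition complex, as in \cite{NS,AY}.

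\section{Linear forms with matrix coefficients}\label{S3}

From now on $\Delta$ and $i$ are as in Theorem~\ref{main}, and
$$r=d-2i+1\geq1.$$
Let $\kk$ be the algebraic closure of $\FF_2$. Let $R=\kk[\Delta]$ be the face ring, with variables $x_u$ and irrelevant ideal $\mm$, and put $x_\sigma=\prod_{u\in\sigma}x_u$. Let $I$ be the ideal generated by the interior vertices. Then $R/I=\kk[\partial\Delta]$, and $I=\mm$ in the closed case. A star denotes the graded dual.

\subsection{A Koszul algebra}

Let $B=\kk[\eta_1,\ldots,\eta_d,y_1,\ldots,y_r]/(\eta_1^2,\ldots,\eta_d^2)$, and let $\eta_0$ be one more variable of square zero. Define a graded commutative algebra $E$ by
$$
E_t=(R_t\otimes B_t)\oplus(I_t\otimes\eta_0B_{t-1}).
$$
Every monomial of $E$ is a product of {\em generators} $x_ub$, where $b\in\{\eta_0,\ldots,\eta_d,y_1,\ldots,y_r\}$ and $u$ is interior if $b=\eta_0$. Call a graded $E$-module {\em linear} if it is generated in degree $0$ and has a linear free resolution.

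\begin{lemma}\label{linear}
The algebra $E$ is Koszul. For $c\geq0$ the following $E$-modules are linear.
\begin{itemize}
\item[(a)] $\bigoplus_{t\geq0}\Omega_{g+t}\otimes B_{c+t}$, with $\eta_0$ acting as zero. Here $\Omega$ is $\mm$, $x_\rho R$, or $x_\rho I$ for a face $\rho$, and $\Omega$ is generated in degree at most $g$.
\item[(b)] $\bigoplus_{t\geq0}(R_t\otimes B_{c+t})\oplus(I_t\otimes\eta_0B_{c+t-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the method of Koszul filtrations \cite{CTV}. For a set $X$ of vertices and a set $Y$ of variables $b$, let $\mathfrak a(X,Y)$ be the ideal spanned by the monomials of $E$ that involve a member of $X$ or $Y$. Build it from $0$ by adding generators one at a time. First, for each $u\in X$ in turn, add the generators $x_ub$, beginning with $b=\eta_0$ if $u$ is interior. Then, for each $b\in Y$ in turn, add the generators $x_ub$ with $u\notin X$, boundary vertices first.

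Consider the step that adds $x_ub$, and let $\mu$ be a monomial of $E$. Since $\Delta$ is flag, $\mu x_ub=0$ exactly when $\mu$ involves a non-neighbor of $u$, or $b^2=0$ and $\mu$ involves $b$. Suppose $\mu x_ub\neq0$. In the first phase, $\mu x_ub$ is divisible in $E$ by an earlier generator $x_ub'$ exactly when $\mu$ involves $b'$. Indeed, $b\neq\eta_0$, so $\mu b/b'\in E$. In the second phase, it is divisible by an earlier generator $x_{u'}b$ of that phase exactly when $\mu$ involves $u'$. Indeed, $u$ is interior whenever $u'$ is, so $\mu x_u/x_{u'}\in E$. Hence every colon ideal that occurs has the form $\mathfrak a(X',Y')$.

So $\mathfrak a(X,Y)$ has a filtration with quotients $(E/\mathfrak a(X',Y'))(-1)$. By induction on the homological degree, all the modules $E/\mathfrak a(X,Y)$ are linear. One of them is $\kk$, so $E$ is Koszul.

The algebras $R$ and $B$ have quadratic monomial relations. In such an algebra an ideal generated by variables is filtered by quotients of the algebra by variables, shifted by one. Iterating, $\Omega_{\geq g}$ is filtered by modules $(R/(X))(-g)$, and $B_{\geq c}$ by modules $(B/(Y))(-c)$. Therefore the module in (a) is filtered by modules $E/\mathfrak a(X,Y\cup\{\eta_0\})$, and the module in (b) by modules $E/\mathfrak a(\emptyset,Y)$.
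\end{proof}

Let $\fg$ be the graded Lie algebra with generators $g_{u,b}$ of degree one, where $g_{u,\eta_0}=0$ for boundary vertices $u$, and with relations
\begin{equation}\label{Lie}
[g_{u,b},g_{u,b'}]=0,\qquad [g_{u,b},g_{w,b'}]=[g_{w,b},g_{u,b'}],\qquad [g_{u,y_s},g_{w,y_s}]=0
\end{equation}
for edges $uw$ and $b\neq b'$. Comparing with the monomial basis of $E_2$, we see that the quadratic dual $E^!$ is the enveloping algebra $U(\fg)$ modulo the squares $g_{u,y_s}^2$. Write $a_{u,b}$ for the generators of $E^!$. If $W$ is an $E^!$-module, the operators
$$
\ell_b=\sum_ux_u\otimes a_{u,b}
$$
on $R\otimes W$ commute, and $\ell_{y_s}^2=0$. Fix a linear system of parameters $t_1,\ldots,t_d$ of $R$ and set
$$
\theta_0=\ell_{\eta_0},\qquad\theta_c=t_c+\ell_{\eta_c}\quad(1\leq c\leq d),\qquad D_s=\ell_{y_s}\quad(1\leq s\leq r).
$$
For a graded $E$-module $M$, let $H_1(M;W)$ be the homology in the middle of
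$$
M_2^*\otimes W\longrightarrow M_1^*\otimes W\longrightarrow M_0^*\otimes W,
$$
where the maps are $\sum_{u,b}x_ub\otimes a_{u,b}$. The Koszul resolution of $\kk$ identifies $H_1(M;E^!)$ with $\bigoplus_p\operatorname{Tor}^E_p(\kk,M)_{p+1}^*$; see \cite[Chapter~2]{PoP}. So it vanishes when $M$ is linear.

\subsection{Generic modules}

We shall need ranks over division rings, whereas $E^!$ has nilpotent elements. We therefore embed it in a finite extension of $U(\fg)$. The construction is a Lie algebra version of the passage between right-angled Coxeter and Artin groups in \cite{DJ}.

For a generator $g=g_{u,y_s}$, let $\xi_{u,s}$ be the derivation of $U(\fg)$ that sends $g$ to $g^2$ and the other generators to $0$. It is well defined. Indeed, it turns a bracket $[g,v]$ occurring in \eqref{Lie} into $[g^2,v]=[g,[g,v]]$, and $[g,v]$ is either $0$ or a bracket of two generators that commute with $g$. The same identity shows that $\xi_{u,s}(\fg_j)\subseteq\fg_{j+1}$ for $j\geq2$. These derivations commute and have square zero. Let
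$$
U=U(\fg)\rtimes\kk[\xi_{u,s}]/(\xi_{u,s}^2)
$$
be the smash product, in which $\xi v+v\xi=\xi(v)$. It is a connected graded Hopf algebra whose generators are primitive of degree one.

The formulas $a_{u,\eta_c}=g_{u,\eta_c}$ and $a_{u,y_s}=g_{u,y_s}+\xi_{u,s}$ define a Hopf algebra map $E^!\to U$. It is injective, since $g_{u,b}\mapsto a_{u,b}$, $\xi_{u,s}\mapsto0$ is a left inverse. A connected graded Hopf algebra is free over any Hopf subalgebra \cite[Theorem~4.4]{MM}. Hence
\begin{equation}\label{exactU}
H_1(M;U)=0\quad\text{for every linear }M.
\end{equation}

Fix a homogeneous basis of $\fg$. For $m\geq1$ put $A_m=U(\fg/\fg_{>m})$ and $U_m=U/(\fg_{>m})$. Then $U_m$ is a free right $A_m$-module on the monomials in the $\xi_{u,s}$. Let $Z_m\subseteq A_m$ be generated by the powers $v^{2^m}$ of the basis elements of degree at most $m$. These powers are central in $U_m$, because $(\operatorname{ad}v)^{2^m}$ sends every generator of $U$ into $\fg_{>m}$. By the Poincar\'e--Birkhoff--Witt theorem, $Z_m$ is a polynomial ring, and $A_m$ is a domain that is finite and free over it. Let $F_m$ be the fraction field of $Z_m$. Then $\DD_m=A_m\otimes_{Z_m}F_m$ is a division ring.

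For $m\geq n$ the projection $U_m\to U_n$ maps $Z_m$ into $Z_n$. Define
$$
V_n^m=U_m\otimes_{Z_m}F_n,\qquad V_n=V_n^n.
$$
These are $U$-modules of finite positive dimension over $F_n$, and for fixed $n$ they form an inverse system. An inverse system $(H^m)$ is {\em pro-zero} if for each $m$ some map $H^{m'}\to H^m$ is zero. This property passes to subsystems, quotients and extensions.

\begin{proposition}\label{generic}
The modules $V_n^m$ have the following properties.
\begin{itemize}
\item[(a)] The quotient of $R\otimes V_n^m$ by the images of $\theta_1,\ldots,\theta_d$ is killed by a power of $\mm$.
\item[(b)] Let $\Psi$ be a matrix over $U$. If $n$ is large, then for all $m\geq n$ the kernel of $\Psi$ on column vectors over $V_n^m$ maps onto its kernel over $V_n$.
\item[(c)] If $M$ is finitely generated and linear, then $m\mapsto H_1(M;V_n^m\otimes_{F_n}V_n^m)$ is pro-zero.
\end{itemize}
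\end{proposition}

\begin{proof}
Let $\fp$ be the kernel of $Z_m\to Z_n$, and let $\overline U_m=U_m\otimes_{Z_m}\kk$ be the fiber at the irrelevant ideal of $Z_m$. It is a finite-dimensional graded algebra that agrees with $U$ in degrees at most $m$.

(a) Choose $p$ with $R_p\subseteq(t_1,\ldots,t_d)$. The cokernel of
$$(\theta_1,\ldots,\theta_d)\colon(R_{p-1}\otimes U_m)^d\to R_p\otimes U_m$$
is a finite $Z_m$-module. Its fiber at the irrelevant ideal is zero, because the $\ell_{\eta_c}$ raise the degree in $\overline U_m$. The prime $\fp$ lies in that ideal, so by Nakayama's lemma the cokernel vanishes at $\fp$.

(b) Let $\OO=A_m\otimes_{Z_m}(Z_m)_\fp\subseteq\DD_m$. The quotient $\OO/\fg_{>n}\OO$ is a central localization of the domain $A_n$ and has finite dimension over a field. So it equals $\DD_n$. Since $\fg_{>n}$ is a Lie ideal, $(\fg_{>n}\OO)^p=(\fg_{>n})^p\OO$. For large $p$ this lies in $\fp\OO$, because the graded algebra $U(\fg_{>n}/\fg_{>m})$ is finite-dimensional modulo the powers $v^{2^m}$ with $\deg v>n$. As $\OO$ is finite over $(Z_m)_\fp$, the ideal $\fp\OO$ lies in its Jacobson radical. Thus $\OO$ is local, with residue ring $\DD_n$.

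In the basis of $\xi$-monomials, $\Psi$ becomes a matrix over $\OO$ whose size does not depend on $m$ or $n$. Row and column operations bring it to the block form $\diag(1,\ldots,1,\Psi')$, where the entries of $\Psi'$ lie in the maximal ideal. Hence its rank over $\DD_m$ is at least its rank over $\DD_n$. These ranks are bounded integers, so they agree for all $m\geq n$ once $n$ is large. Then $\Psi'=0$, and every kernel vector over $V_n$ lifts to one over $U_m\otimes_{Z_m}(Z_m)_\fp$. Its image over $V_n^m$ is the required lift.

(c) Put $V=V_n^m$. Each $v^{2^m}$ is primitive and acts on $V$ as a scalar, so it acts on $V\otimes V$ as zero. Hence $U$ acts on $V\otimes V$ through $\overline U_m$. Consider the map
$$
\overline U_m\otimes_\kk V\to V\otimes_{F_n}V,\qquad f\otimes w\mapsto f\cdot(1\otimes w).
$$
It is onto, since $gw'\otimes w=g\cdot(w'\otimes w)+w'\otimes gw$ for every generator $g$ of $U$. The dimensions agree, so it is bijective. It gives isomorphisms $H_1(M;V\otimes V)\cong H_1(M;\overline U_m)\otimes V$ that are compatible as $m$ varies.

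Now let $m'$ exceed both $m$ and the top degree of $\overline U_m$. A homogeneous cycle in $M_1^*\otimes\overline U_{m'}$ of degree at least $m'$ maps to zero in $M_1^*\otimes\overline U_m$. One of smaller degree is a cycle over $U$, and so a boundary by \eqref{exactU}.
\end{proof}

\section{Partition complexes and their squares}\label{S4}

\subsection{Local cohomology}

For a face $\sigma$, let $R_\sigma$ be the face ring of the closed star $\st\sigma$. Put $I_\sigma=IR_\sigma$ if $\sigma\in\partial\Delta$, and $I_\sigma=R_\sigma$ otherwise. Both are zero if $\sigma$ is not a face. Thus a monomial with support $\pi$ occurs in $R_\sigma$ when $\sigma\cup\pi\in\Delta$, and in $I_\sigma$ when $\sigma\cup\pi\in\Delta\setminus\partial\Delta$. For $L\in\{R,I\}$ and a face $\rho$, define complexes of $R$-modules
$$
P_\rho(L)=\bigoplus_{\sigma\neq\emptyset}L_{\rho\cup\sigma},\qquad Q_\rho(L)=\bigoplus_{\sigma,\sigma'\neq\emptyset}L_{\rho\cup\sigma\cup\sigma'}.
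$$
The cohomological degrees are $|\sigma|-1$ and $|\sigma|+|\sigma'|-2$. The differentials are the sums of the restriction maps that add one vertex to $\sigma$ or to $\sigma'$.

In the multidegree of a monomial with support $\pi$, the complex $P_\rho(L)$ is the cochain complex of $\st(\rho\cup\pi)$. For $L=I$ it is taken relative to the star of $\rho\cup\pi$ in $\partial\Delta$. Stars of nonempty faces are cones, so $L_\rho\to P_\rho(L)$ is a quasi-isomorphism, except in $R$-degree $0$ when $\rho=\emptyset$. In that degree $P_\emptyset(R)$ and $P_\emptyset(I)$ compute $H^*(\Delta)$ and $H^*(\Delta,\partial\Delta)$. Applying this to each $\rho\cup\sigma$ shows that $P_\rho(L)\to Q_\rho(L)$ is always a quasi-isomorphism.

For a cochain complex, the truncation $\tau_{\leq p}$ is the subcomplex of all elements of degree less than $p$ and all cocycles of degree $p$. Let $Q'(I)\subseteq Q_\emptyset(I)$ be obtained by applying $\tau_{\leq d-2}$ to the part of $R$-degree $0$.

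\begin{lemma}\label{local}
The complexes $Q_\rho(R)$, $Q_\rho(I)$ and $Q'(I)$ have local hypercohomology only in degree $d$, and
$$
H^d_\mm(Q_\rho(R))^*\cong x_\rho R\cap I,\qquad H^d_\mm(Q_\rho(I))^*\cong x_\rho R\cap\mm,\qquad H^d_\mm(Q'(I))^*\cong R.
$$
For an interior vertex $u$, the map $x_u\colon Q_\emptyset(R)\to Q'(I)$ induces $x_u\colon R\to I$.
\end{lemma}

\begin{proof}
We may work over $\FF_2$. For $\sigma\neq\emptyset$, the star $\st\sigma$ is a homology ball. Its interior faces are those that contain $\sigma$ and are not in $\partial\Delta$. The face ring of a homology ball is Cohen--Macaulay, and its canonical module is the ideal of interior faces \cite[Theorem~II.7.3]{Sta}. So $R_\sigma$ and $I_\sigma$ are Cohen--Macaulay of dimension $d$, and local duality gives
$$H^d_\mm(R_\sigma)^*\cong x_\sigma R\cap I,\qquad H^d_\mm(I_\sigma)^*\cong x_\sigma R.$$
This settles the case $\rho\neq\emptyset$.

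The restrictions and the inclusions $I_\sigma\subseteq R_\sigma$ have cokernels of dimension less than $d$. They therefore induce injective multigraded maps between the ideals above, and over $\FF_2$ these are the inclusions. The resulting complex $\bigoplus_{\sigma\neq\emptyset}x_\sigma R$ resolves $\mm$, since in each multidegree it is the chain complex of a simplex. Its intersection with $I$ resolves $I$. This settles $Q_\emptyset(I)$ and $Q_\emptyset(R)$.

Since $\Delta$ is connected, $H^{d-1}(\Delta,\partial\Delta)=\FF_2$, and this is the only cohomology of $Q_\emptyset(I)/Q'(I)$. So $Q'(I)$ has local hypercohomology only in degree $d$, with dual $\Omega$ in an exact sequence $0\to\mm\to\Omega\to\FF_2\to0$. The cone of $I\to Q'(I)$ has cohomology of finite length, in degrees at most $d-2$. Hence $\Omega=H^d_\mm(I)^*$, and this module has no socle. Let $\omega$ span $\Omega_0$ and write $x_u\omega=\epsilon_ux_u$ with $\epsilon_u\in\FF_2$. Then $\epsilon_u=\epsilon_w$ for every edge $uw$, and the $\epsilon_u$ are not all zero. So they all equal $1$ and $\Omega\cong R$. The last assertion follows by composing with the inclusion $Q'(I)\subseteq Q_\emptyset(R)$, which induces $I\subseteq R$.
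\end{proof}

Each of the ideals in Lemma~\ref{local} occurs in Lemma~\ref{linear}(a) and is generated in degree at most $|\rho|+1$.

\subsection{A complex and its square}

Let $\Lambda$ be the graded dual of $\kk[\eta_1,\ldots,\eta_d]/(\eta_1^2,\ldots,\eta_d^2)$. Put $S=\kk[y_1,\ldots,y_r]$, and let $S_J$ be its localization at the $y_s$ with $s\in J$. The \v{C}ech complex $\check S=\bigoplus_{J\subseteq[r]}S_J$ has cohomology only at $J=[r]$, where it is a shift of $S^*$. So there is a $B$-linear quasi-isomorphism $\Lambda\otimes\check S\to B^*$.

Let $W$ be one of the modules $V_n^m$, and write $F=F_n$. With a formal symbol $\varepsilon$, define
$$
C_\rho(W)=\big(P_\rho(I)\oplus P_\rho(R)\varepsilon\big)\otimes\Lambda\otimes\check S\otimes W.
$$
Its differential $\partial$ is the sum of the differentials of $P_\rho$ and $\check S$, the map $\varepsilon\mapsto\theta_0$, and
$$
\sum_{c=1}^d\theta_c\eta_c+\sum_{s=1}^rD_sy_s.
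$$
Consider an element of the summand $(\sigma,J)$ with $R$-degree $p$ and $y$-degree $t$. Let $h\geq0$ be its degree in $\Lambda$ plus the number of symbols $\varepsilon$. We assign it
\begin{equation}\label{grading}
\text{{\em degree} }\ p+(|\sigma|-1)+|J|-r\qquad\text{and}\qquad\text{{\em weight} }\ p+h-t-r.
\end{equation}
Then $\partial$ raises the degree by one and preserves the weight. Write $H^j(\,\cdot\,)_e$ for cohomology in degree $j$ and weight $e$.

Replacing $\Lambda\otimes\check S$ by $B^*$ gives a quasi-isomorphic complex $K_\rho(W)$, in which $B_c^*$ has degree $0$ and weight $c$. This complex vanishes in negative degrees. In each weight its differential is a finite matrix over $U$ that does not depend on $W$.

Choose bases of $\Lambda$ and $W$, the first homogeneous. Then $C_\rho(W)=\bigoplus_\alpha L_\alpha$. The index $\alpha$ records $\sigma$, $J$, a type $L\in\{R,I\}$ and two basis vectors, and $L_\alpha=L_{\rho\cup\sigma}\otimes S_J\otimes F$. The differential is given by a matrix $\partial=(\partial_{\alpha\beta})$ over the commutative ring $R\otimes S\otimes F$, combined with restriction and localization. This matrix has square zero.

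\begin{definition}[The square]
Let $T_\rho(W)$ be the space of matrices $b=(b_{\alpha\alpha'})$ with
$$b_{\alpha\alpha'}\in L_{\rho\cup\sigma\cup\sigma'}\otimes S_{J\cup J'}\otimes F,$$
where $L=R$ if both indices have type $R$, and $L=I$ otherwise. Its differential is
$$\delta b=\partial b+b\,\partial^\tr.$$
Degree and weight are given by \eqref{grading}, with $|\sigma|-1$, $|J|$ and $h$ summed over the two indices.
\end{definition}

If $v\in C_\rho(W)$ is a cocycle of degree $j$ and weight $e$, then $vv^\tr$ is a cocycle of degree $2j+r$ and weight $2e+r$. Without coordinates, $T_\rho(W)$ is
\begin{equation}\label{Tform}
\big(Q_\rho(I)\oplus Q_\rho(I)\varepsilon'\oplus Q_\rho(I)\varepsilon''\oplus Q_\rho(R)\varepsilon'\varepsilon''\big)\otimes\Lambda\otimes\Lambda\otimes(\check S\otimes_S\check S)\otimes(W\otimes_FW),
\end{equation}
so it is functorial in $W$. Let $T'(W)\subseteq T_\emptyset(W)$ be the subcomplex in which the three copies of $Q_\emptyset(I)$ are replaced by $Q'(I)$.

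\begin{proposition}\label{square}
For fixed $n$, the following inverse systems are pro-zero:
\begin{itemize}
\item[(a)] $H^j(T_\rho(V_n^m))_e$, whenever $e\geq j+3$ and $j\leq d-2-|\rho|$;
\item[(b)] $H^{d-1}(T'(V_n^m))_{d+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We make three reductions, all natural in $W=V_n^m$. First, replace $\check S\otimes_S\check S$ in \eqref{Tform} by the quasi-isomorphic module $S^*$.

Second, mark the operators on the two factors by primes, and put $\eta_c=\eta_c'$ and $\zeta_c=\eta_c'+\eta_c''$. Then
$$
\theta_c'\eta_c'+\theta_c''\eta_c''=(\theta_c'+\theta_c'')\eta_c+\theta_c''\zeta_c.
$$
As $2t_c=0$, the sums $\theta_c'+\theta_c''$ for $0\leq c\leq d$ and the sums $D_s'+D_s''$ are the operators $\ell_b$ of the $U$-module $W\otimes W$.

Third, the $\zeta_c$ make the whole complex a Koszul complex on $\theta_1'',\ldots,\theta_d''$. By Proposition~\ref{generic}(a) and Nakayama's lemma, these operators generate the unit ideal of the commutative operator ring $R_{x_u}[\theta_1'',\ldots,\theta_d'']$. So the complex becomes acyclic when any $x_u$ is inverted, and its cohomology equals its local hypercohomology. By Lemma~\ref{local}, we may replace each complex $Q$ in \eqref{Tform} by the corresponding module $\Omega^*$, placed in cohomological degree $d$.

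Filter the result by the degree $p\in[0,d]$ in the duals of the $\zeta_c$, and by the number $h\in[0,2]$ of symbols $\varepsilon$. The graded pieces are sums of complexes $\Omega^*\otimes B^*\otimes W\otimes W$ with differential $\sum_{b\neq\eta_0}b\,\ell_b$. The term $\Omega_g^*\otimes B_c^*$ has degree $j=d-g$ and weight $e=c+p+h-g$, so
$$
c=(e-j)+(d-p)-h.
$$
In case (a) we get $c\geq1$ and $g\geq|\rho|+2$. The cohomology at this term is therefore $H_1(M;W\otimes W)$ for the module $M=\bigoplus_{t\geq0}\Omega_{g-1+t}\otimes B_{c-1+t}$. By Lemma~\ref{linear}(a) and Proposition~\ref{generic}(c), it is pro-zero.

In case (b) we have $g=1$ and $e-j=2$. On the subcomplex spanned by $1$ and $\varepsilon'+\varepsilon''$ we have $\Omega=R$ and $h\leq1$. Thus $c\geq1$ and the same argument applies. In the quotient, the differential contains the map $\varepsilon'\varepsilon''\mapsto(\theta_0'+\theta_0'')\varepsilon''$. Filter the quotient by $p$ alone. In weight $d+1$ and degree $d-g$, a graded piece is a sum of copies of
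$$
\big((R_g^*\otimes B^*_{d-p+g})\oplus(I_g^*\otimes B^*_{d-p+g-1})\big)\otimes W\otimes W.
$$
By the last assertion of Lemma~\ref{local}, the cohomology at $g=1$ is $H_1(M;W\otimes W)$ for the module $M$ of Lemma~\ref{linear}(b) with $c=d-p$. So it is pro-zero as well.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S5}

\subsection{Diagonals}

Let $G_\rho(W)=\bigoplus_\alpha L_\alpha$, graded as the space of diagonal matrices in $T_\rho(W)$. Give it the differential $\partial^{[2]}=(\partial_{\alpha\beta}^2)$, which has degree two. In characteristic two,
\begin{equation}\label{frob}
\diag(\partial b\,\partial^\tr)=\partial^{[2]}\diag b\qquad\text{for symmetric }b.
\end{equation}

Every monomial in the $x_u$ and $y_s^{\pm1}$ is uniquely of the form $x_\pi y_J\mu^2$, where $y_J=\prod_{s\in J}y_s$. It occurs in $L_{\rho\cup\sigma}\otimes S_{J'}$ exactly when $\mu$ occurs in $L_{\rho\cup\pi\cup\sigma}\otimes S_{J'}$. Therefore
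\begin{equation}\label{split}
G_\rho(W)\cong\bigoplus_{\pi,\,J}C_{\rho\cup\pi}(W)^{(2)},
\end{equation}
where the superscript denotes extension of scalars along the squaring map $F\to F$. In the summand $(\pi,J)$, an element of degree $j'$ and weight $e'$ acquires degree $2j'+r+|\pi|$ and weight $2e'+r+|\pi|-|J|$.

The next lemma is an elementary form of the Smith theory of tensor squares; compare \cite{LT}.

\begin{lemma}\label{diagonal}
Suppose that $G_\rho(W)$ is exact in weight $e_0$ and all degrees less than $j_0$. Let $b_p\in T_\rho(W)$ have weight $e_0$ and degree $j_0-p$, and suppose that
\begin{equation}\label{chain}
b_0=\delta b_1,\qquad b_p+b_p^\tr=\delta b_{p+1}\quad(p\geq1).
\end{equation}
Then $\diag b_0$ lies in the image of $\partial^{[2]}$.
\end{lemma}

\begin{proof}
The complex $T_\rho(W)$ vanishes in degrees less than $-r$. So there is $N\geq2$ with $b_p=0$ for $p>N$, and we use induction on $N$. The matrix $b_N$ is symmetric. By \eqref{frob},
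$$
\diag(\delta b_{N-1})=\diag\big(\partial(b_{N-1}+b_{N-1}^\tr)\big)=\diag(\partial b_N\partial^\tr)=\partial^{[2]}\diag b_N.
$$
For $N=2$ this is the claim.

For $N\geq3$ the left side is $\diag(b_{N-2}+b_{N-2}^\tr)=0$. By exactness, $\diag b_N=\partial^{[2]}\diag c$ for a diagonal matrix $c$. Then $b_N+\partial c\,\partial^\tr$ is symmetric with zero diagonal, so it equals $f+f^\tr$ for some homogeneous $f$. Since $\delta(\partial c\,\partial^\tr)=0$, the matrix $b_{N-1}+\delta f$ is symmetric. Replacing $b_{N-1}$ by it and $b_N$ by $0$ preserves \eqref{chain} and lowers $N$.
\end{proof}

\subsection{A vanishing theorem}

\begin{theorem}\label{vanish}
Let $\rho$ be a face, and let $j,e$ be integers such that either
\begin{itemize}
\item[(i)] $e\geq j+2$ and $2j+r+|\rho|\leq d-2$, or
\item[(ii)] $\rho=\emptyset$, $j=i-1$ and $e=i$.
\end{itemize}
Then $H^j(C_\rho(V_n))_e=0$ for all sufficiently large $n$.
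\end{theorem}

\begin{proof}
We use induction on $j$. The case $j<0$ is clear from $K_\rho$. Put $j_0=2j+r$ and $e_0=2e+r$. In both cases $j_0+|\rho|\leq d-1$ and $e_0\geq j_0+2$.

We first check that $G_\rho(V_n)$ is exact in weight $e_0$ and degrees less than $j_0$, for large $n$. By \eqref{split}, this concerns finitely many groups $H^{j'}(C_{\rho\cup\pi}(V_n))_{e'}$ with $j'\geq0$, where
$$2j'+|\pi|<2j\qquad\text{and}\qquad 2e'+|\pi|\geq2e.$$
These inequalities give $j'<j$, $e'-j'>e-j\geq1$ and $2j'+r+|\rho\cup\pi|\leq d-2$. So the groups vanish by induction. We also take $n$ so large that Proposition~\ref{generic}(b) applies to the differential of $K_\rho$ in degree $j$ and weight $e$.

Let $N=j_0+r+1$. By Proposition~\ref{square}, we can choose $n=m_N\leq\cdots\leq m_1\leq m_0$ so that the map from level $m_p$ to level $m_{p+1}$ is zero on $H^{j_0-p}(T_\rho)_{e_0}$. For $p=0$ in case (ii), where $(j_0,e_0)=(d-1,d+1)$, we require this for $T'$ instead.

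Take a class in $H^j(C_\rho(V_n))_e$. It lifts to the class of a cocycle $v\in C_\rho(V_n^{m_0})$. In case (ii) we choose $v$ as follows. Applying $\tau_{\leq j}$ to $P_\emptyset(R)$ and $P_\emptyset(I)$ in $R$-degree $0$ defines a subcomplex of $C_\emptyset(V_n^{m_0})$. The quotient has cohomology only in degrees greater than $j$, so we may take $v$ in this subcomplex. Since $2j\leq d-2$, we then have $vv^\tr\in T'(V_n^{m_0})$.

The cocycle $b_0=vv^\tr$ becomes a coboundary $\delta b_1$ at level $m_1$. As $b_0$ is symmetric, $b_1+b_1^\tr$ is a cocycle, and it becomes a coboundary $\delta b_2$ at level $m_2$. Continue in this way. The element $b_N$ is zero for degree reasons, so at level $n$ we obtain a sequence satisfying \eqref{chain}.

By Lemma~\ref{diagonal}, the vector $\diag(vv^\tr)=(v_\alpha^2)_\alpha$ is a coboundary in $G_\rho(V_n)$. It is the image of $v$ in the summand $(\pi,J)=(\emptyset,\emptyset)$ of \eqref{split}. Extension of scalars between fields is faithfully flat, so $v$ is a coboundary in $C_\rho(V_n)$.
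\end{proof}

\subsection{Finishing the proof of Theorem~\ref{main}}

If $j\leq i-2$, then $2j+r\leq d-3$. So Theorem~\ref{vanish} provides a module $V=V_n$ for which the weight $i$ part $K$ of $K_\emptyset(V)$ satisfies
\begin{equation}\label{acyclic}
H^j(K)=0\qquad(j<i).
\end{equation}
The inclusions $L\subseteq P_\emptyset(L)$ define a subcomplex $K'\subseteq K$. It lives in degrees $0\leq j\leq i$, with terms
$$
\big((I_j\otimes B^*_{i-j})\oplus(R_j\otimes B^*_{i-j-1})\big)\otimes V.
$$
The quotient $P_\emptyset(L)/L$ maps quasi-isomorphically onto its part of $R$-degree $0$, on which all $\theta_c$ and $D_s$ act as zero. Hence $\dim H^j(K/K')=q_j\dim V$, where
$$
q_j=\beta_j(\Delta,\partial\Delta)\dim B_i+\widetilde\beta_j(\Delta)\dim B_{i-1}
$$
and $\widetilde\beta_j$ is the reduced Betti number. By \eqref{acyclic}, the connecting map $H^{j-1}(K/K')\to H^j(K')$ is bijective for $j<i$ and injective for $j=i$. The Hilbert series of $B$ is $(1+x)^d/(1-x)^r$. Taking the Euler characteristic of $K'$ and dividing by $(-1)^i\dim V$, we obtain
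\begin{equation}\label{euler}
[x^i]\,\big(\Hilb(I,x)-x\Hilb(R,x)\big)\frac{(1-x)^d}{(1+x)^r}\ \geq\ \sum_{j=0}^{i-1}(-1)^{i-1-j}q_j.
\end{equation}

It remains to identify the two sides. With $z=x/(1+x)^2$ we have $(1-x)^d=(1+x)^d(1-4z)^{d/2}$. Applying \eqref{coef} to this polynomial and replacing $x$ by $-x$ gives
$$
N(d,i)=[x^i]\frac{(1+x)^{d+1}}{(1-x)^r}=\dim B_i+\dim B_{i-1}.
$$
In the same way $N(d-1,i)=\dim B_i-\dim B_{i-1}$. So $\dim B_i=N^+(d,i)$ and $\dim B_{i-1}=N^-(d,i)$.

If $\Delta$ is not closed, then $q_0=0$ and
$$
h(\Delta,x)-h(\partial\Delta,x)=(1-x)^{d-1}\big(\Hilb(I,x)-x\Hilb(R,x)\big).
$$
By \eqref{coef}, the left side of \eqref{euler} is $\hg_i(\Delta)$. This proves \eqref{bdry}.

If $\Delta$ is closed, then $\Hilb(I,x)=\Hilb(R,x)-1$, so the left side of \eqref{euler} is $\gamma_i(\Delta)+(-1)^{i-1}N^+(d,i)$. On the right side, $q_0=N^+(d,i)$ and $q_j=N(d,i)\beta_j(\Delta)$ for $j\geq1$. The two terms $(-1)^{i-1}N^+(d,i)$ cancel, and \eqref{closed} follows. \qed

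\end{document}
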